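\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hR}{\hat R}
\newcommand{\hX}{\hat X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On regular alterations over henselian local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that de Jong's alteration theorem holds over every quasi-excellent henselian local
ring, and in particular over every complete noetherian local ring, of any dimension. In
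residue characteristic $p>0$, the degree of the alteration can be taken to be a power of $p$.
The same holds over formal models of affinoid algebras over discretely valued fields with
perfect residue field. As a consequence, every integral quasi-excellent scheme admits a
regular projective alteration locally for the Nisnevich topology.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

A central problem in algebraic geometry is to dominate a singular scheme by a regular one
which is proper over it. For quasi-excellent schemes this can be done birationally in residue
characteristic zero \cite{Te1} and in dimension at most three \cite{CP}. In other cases one
relies on alterations, that is, on proper surjective generically finite morphisms. De Jong
\cite{dJ1}, \cite{dJ2} constructed regular alterations of schemes of finite type over an
excellent base of dimension at most two. Gabber showed that their degree can be made prime to
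a given invertible prime $\ell$ (see \cite[Exp.\,X]{ILO}). Temkin \cite{Te2} showed that the
degree need only involve the residue characteristics, and allowed bases of dimension three.

Much less is known over a base of higher dimension. The best general result is Gabber's local
uniformization theorem \cite[Exp.\,VII, IX]{ILO}. It covers a quasi-excellent scheme, for the
topology of alterations, by finitely many regular schemes, but these are not proper over it.
As far as we know, it has remained open whether a complete local domain of dimension at least
four and positive residue characteristic has a regular alteration of any degree. This is why
finite type hypotheses appear in results of local algebra which use alterations, such as
those of \cite{Ku}.
\medskip

Our main theorem settles this question, with the bound on the degree that is known for
varieties. Throughout the paper $p$ is a fixed prime, and schemes are noetherian and separated.

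\begin{theorem}
\label{thm:main}
Let $R$ be a quasi-excellent henselian local ring of residue characteristic $p$. Let $X$ be an
integral scheme of finite type over $R$, and let $Z\varsubsetneq X$ be a closed subset. Then
there is a projective alteration $\varphi:X'\to X$, of degree a power of $p$, such that $X'$
is regular and $\varphi^{-1}(Z)$ is the support of a strict normal crossings divisor.
\end{theorem}

The proof also applies to a class of rings which are not local.

\begin{theorem}
\label{thm:formal}
The conclusion of Theorem~\ref{thm:main} holds when $R$ is a quotient of a ring of restricted
power series $O\langle t_1,\dots,t_n\rangle$, where $O$ is a complete discrete valuation ring
with perfect residue field of characteristic $p$.
\end{theorem}

In particular, every reduced and irreducible affinoid space over $\Frac O$ has a global
alteration with a regular formal model, whose reduced special fibre has strict normal
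crossings. The results of Hartl \cite{Ha} and Temkin \cite{Te3} give semistable models, which
we do not claim, but they are local and concern smooth spaces.

For arbitrary quasi-excellent schemes, Theorem~\ref{thm:main} strengthens Gabber's theorem as
follows.

\begin{corollary}
\label{cor:nis}
Let $X$ be an integral quasi-excellent scheme, let $Z\varsubsetneq X$ be closed, and let
$x\in X$ have residue characteristic $p$. Then there is an \'etale neighbourhood $(U,u)$ of
$x$, with $\kappa(u)=\kappa(x)$, such that the conclusion of Theorem~\ref{thm:main} holds for
every irreducible component of $U$ and the preimage of $Z$ in it.
\end{corollary}

We do not prove that one can take $U=X$. That question remains open, even for local $X$.
\medskip

Our starting point is the method by which Adamus and Bilski \cite{AB} approximate complex
analytic sets by Nash sets. They adjoin to the equations of a set the cofactors supplied by
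the Nullstellensatz. This turns the geometric properties to be kept into polynomial
identities, and all the functions involved are then approximated together by a theorem of
Artin type. We treat a regular alteration in this way, in order to carry it from the
completion $\hR$ down to $R$. Over $\hR$, an approximation which respects the ideal of a
discriminant makes the problem algebraic in one variable, and allows an induction on dimension.

Several ingredients come from Gabber's proof of local uniformization: the use of Epp's theorem
and of generically \'etale normalizations \cite[Exp.\,IV]{ILO}, algebraization in one variable
\cite[Exp.\,V]{ILO}, and approximation with a fixed associated graded ring
\cite[Exp.\,III]{ILO}. We add three things. The induction is run without ever localizing, by
reducing it to a statement about a single function (Lemma~\ref{lem:one}). The algebraization
costs only an extension of $p$-power degree (Propositions~\ref{prop:tame}
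and~\ref{prop:alg}). Finally, the approximation is applied to a whole projective alteration
and preserves its degree (Proposition~\ref{prop:descent}).
\medskip

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:complete} deals with complete
rings and proves Theorem~\ref{thm:formal}. Theorem~\ref{thm:main} and
Corollary~\ref{cor:nis} are proved in Section~\ref{sec:approx}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Alterations}

An \emph{alteration} of an integral scheme $X$ is a proper dominant morphism $X'\to X$, with
$X'$ integral, whose \emph{degree} $[K(X'):K(X)]$ is finite. A \emph{$p$-resolution} of a pair
$(X,Z)$ is an alteration as in Theorem~\ref{thm:main}. The divisor may be empty and the degree
may be $1$. We write ``snc'' for ``strict normal crossings''.

An integral scheme $S$ is \emph{universally $p$-resolvable} if $(Y,Z)$ has a $p$-resolution
for every alteration $Y\to S$ and every closed $Z\varsubsetneq Y$. We use the same term for a
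domain and its spectrum. We need the following parts of two theorems of Temkin. Their
prime-to-$\ell$ predecessors are \cite[Exp.\,X, Thms.\,3.4, 3.5]{ILO}.

\begin{theorem}[{cf. \cite[Thms.\,4.2.1, 4.3.1]{Te2}}]
\label{thm:temkin}
Let $S$ be a universally $p$-resolvable quasi-excellent integral scheme whose residue
characteristics belong to $\{0,p\}$. Let $X$ be integral, dominant and of finite type over
$S$, and let $Z\varsubsetneq X$ be closed.
\begin{itemize}
\item[(i)] The pair $(X,Z)$ has a $p$-resolution $X'$.
\item[(ii)] Suppose that $X$ is affine, that $Z$ is the zero set of a function, that the
generic fibre of $X$ is a smooth geometrically irreducible curve, and that the reduced generic
fibre of $Z$ is \'etale over $K(S)$. Then one can choose $X'$ with
$K(X')=K(X)\otimes_{K(S)}K'$, where $K'/K(S)$ is an extension of $p$-power degree.
\end{itemize}
\end{theorem}

(In (ii), Temkin's $X'$ is a modification of the strict transform of $X$ under an alteration
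of $S$ of $p$-power degree.)

\subsection{Complete domains and Weierstrass preparation}
\label{sec:weier}

In this paper, a \emph{complete domain} is a domain of one of the following two types:
\begin{itemize}
\item[(L)] a complete noetherian local domain of residue characteristic $p$;
\item[(F)] an $O$-flat quotient of some $O\langle t_1,\dots,t_n\rangle$, with $O$ as in
Theorem~\ref{thm:formal}.
\end{itemize}
These rings are excellent (for type (F), see \cite{KS}). A domain which is a finite extension
of a complete domain is a complete domain of the same type.

A \emph{standard ring} is a ring $A$ of one of the following forms, with $n\geq1$:
\begin{itemize}
\item $\Lambda[[t_1,\dots,t_n]]$, where $\Lambda$ is a field of characteristic $p$ or a
complete discrete valuation ring of residue characteristic $p$;
\item $\Lambda\langle t_1,\dots,t_n\rangle$, where $\Lambda$ is a complete discrete valuation
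ring with perfect residue field of characteristic $p$.
\end{itemize}
Let $\pi$ be a uniformizer of $\Lambda$, with $\pi=0$ if $\Lambda$ is a field. Let $\fa$ be the
maximal ideal of $A$ in the first case, and $\fa=\pi A$ in the second. Let $B\subset A$ be the
ring of the same kind in $t_1,\dots,t_{n-1}$, and set $D=B[t_n]$. Then $A$ is an adic
completion of the excellent ring $D$, so the homomorphism $D\to A$ is regular.

Any $g\in A\setminus\pi A$ becomes distinguished in $t_n$ after a suitable substitution
$t_i\mapsto t_i+t_n^{N_i}$ ($i<n$), and divisors of distinguished elements are distinguished.
By the Weierstrass theorems, a distinguished $g$ is a unit times an element of $D$, and
$A=D+gA$. Since also $A=D+\fa$, we obtain
\begin{equation}
\label{eq:weier}
A=D+g\,\fa\quad\text{for every distinguished }g.
\end{equation}

\subsection{Generically \'etale normalizations}

The local result is the Cohen--Gabber theorem.

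\begin{theorem}[{\cite[Exp.\,IV, Thm.\,2.1.1]{ILO}}]
\label{thm:cg}
A reduced equidimensional complete noetherian local ring of characteristic $p$ and dimension
$n$ is finite, torsion-free and generically \'etale over a subring $\kappa[[t_1,\dots,t_n]]$,
where $\kappa$ is a coefficient field.
\end{theorem}

Its affine counterpart is well known.

\begin{lemma}
\label{lem:noether}
A reduced algebra $C$ of finite type and of pure dimension $n$ over a perfect field $\kappa$ of
characteristic $p$ is finite and generically \'etale over a polynomial subring
$\kappa[t_1,\dots,t_n]$.
\end{lemma}

\begin{proof}
Choose $f_1,\dots,f_n\in C$ whose differentials form a basis at each generic point
(denominators can be cleared by $p$-th powers). Let $\kappa[g_1,\dots,g_n]\subset C$ be any
Noether normalization. Each $f_i$ satisfies a monic equation whose coefficients are
polynomials in the $g_j$ of degree at most $m$, say. Set $t_i=f_i+g_i^q$, where $q>m$ is a
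power of $p$. Then $dt_i=df_i$.

Let $v$ be a valuation, trivial on $\kappa$, of the function field of a component of
$\Spec C$. If $v(g_i)=\min_jv(g_j)<0$, then $v(f_i)\geq m\,v(g_i)$, and hence
$v(t_i)=q\,v(g_i)<0$. Thus the $g_i$ are integral over $\kappa[t_1,\dots,t_n]$.
\end{proof}

\subsection{Elimination of wild ramification}

We use Epp's theorem in the following form.

\begin{theorem}[{cf. \cite{Ep}, \cite[Tag 09F9]{St}}]
\label{thm:epp}
Let $O\subset Q$ be an extension of discrete valuation rings, where $O$ is complete with
perfect residue field $k_0$ of characteristic $p$. Suppose that the largest perfect subfield of
the residue field of $Q$ is algebraic over $k_0$. Then there is a finite extension $K'$ of
$K=\Frac O$ with the following property. For every finite extension $K''$ of $K'$, the
normalization of $Q$ in $(\Frac Q\otimes_KK'')_{\rm red}$ has ramification index $1$ over the
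valuation ring of $K''$ at each maximal ideal.
\end{theorem}

(Epp's theorem is the case $K''=K'$. Since $k_0$ is perfect, the resulting extensions of
valuation rings are formally smooth, and this persists under further extension of $K'$.)

\begin{lemma}
\label{lem:wild}
Let $K$ be a complete discretely valued field of residue characteristic $p$, and let $K'/K$ be
finite. Then there is an extension $K_1/K$ of $p$-power degree such that $K'K_1/K_1$ is tamely
ramified.
\end{lemma}

\begin{proof}
We may assume that $K'/K$ is normal. Its purely inseparable part can be absorbed in $K_1$, so
we may assume that $K'$ is the fixed field of an open normal subgroup $N$ of the absolute
Galois group $G$. The wild inertia group $\Pi\subset G$ is a normal pro-$p$ subgroup, and it
has a closed complement $H$ by \cite{KPR}. By compactness, $\Pi\cap HN'\subset N$ for some open
normal subgroup $N'$ of $G$. Let $K_1$ be the fixed field of $HN'$. Its degree is
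$[\Pi:\Pi\cap HN']$, and its wild inertia group $\Pi\cap HN'$ acts trivially on $K'$.
\end{proof}

\subsection{Approximation}

\begin{theorem}[{\cite{Po}}]
\label{thm:popescu}
Let $(R,\fm)$ be a quasi-excellent henselian local ring, and let $\nu\geq1$. Every solution in
$\hR$ of a finite system of polynomial equations over $R$ is congruent modulo $\fm^\nu$ to a
solution in $R$.
\end{theorem}

The next lemma is taken from \cite[\S3]{CdJ}. We include the proof, because our ideal $\fm$
will not lie in the Jacobson radical.

\begin{lemma}
\label{lem:gr}
Let $\fm$ be an ideal of a noetherian ring $S$, and let
$S^a\xrightarrow{\alpha}S^b\xrightarrow{u}S$ be exact. Then there is an integer $r$ with the
following property. If $\alpha'\equiv\alpha$ and $u'\equiv u$ modulo $\fm^{r+1}$, and
$u'\alpha'=0$, then $\gr_\fm(S/u(S^b))=\gr_\fm(S/u'(S^b))$ as quotients of $\gr_\fm S$.
\end{lemma}

\begin{proof}
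Set $\fm^i=S$ for $i\leq0$, and write $y\in\fm^i$ if all entries of a vector $y$ lie in
$\fm^i$. By the Artin--Rees lemma, there is $r\geq0$ such that every element of $\fm^j$ in the
image of $u$, or of $\alpha$, has a preimage in $\fm^{j-r}$. If $y\in\fm^{j-r}$, then
$uy\equiv u'y$ modulo $\fm^{j+1}$. It therefore suffices to show that every element
$u'y\in\fm^j$ also has a preimage under $u'$ in $\fm^{j-r}$.

Suppose that $y\in\fm^i$ with $0\leq i<j-r$. Then $uy\in\fm^{i+r+1}$, so $uy=uy_1$ with
$y_1\in\fm^{i+1}$. Hence $y-y_1=\alpha z$ with $z\in\fm^{i-r}$. The vector
$y-\alpha'z=y_1+(\alpha-\alpha')z$ lies in $\fm^{i+1}$ and has the same image under $u'$ as
$y$. We conclude by iteration.
\end{proof}

\section{Alterations over complete domains}
\label{sec:complete}

The goal of this section is the following result.

\begin{theorem}
\label{thm:complete}
Every complete domain is universally $p$-resolvable.
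\end{theorem}

We first show that modifications need not be considered. The device of monomializing
differences is that of \cite[Lemma\,4.7]{BM}.

\begin{lemma}
\label{lem:one}
Let $R$ be a quasi-excellent domain. Suppose that $(\Spec R',V(f))$ has a $p$-resolution for
every normal domain $R'\supset R$ finite over $R$ and every nonzero $f\in R'$. Then $R$ is
universally $p$-resolvable.
\end{lemma}

\begin{proof}
Let $Y\to\Spec R$ be an alteration and let $Z\varsubsetneq Y$ be closed. Blow up $Z$ and apply
Chow's lemma. This gives a proper birational morphism $Y_1\to Y$, where $Y_1$ is an integral
closed subscheme of some $\PP^r_R$, and the preimage of $Z$ in $Y_1$ is the support of a
Cartier divisor. Let $R'$ be the normalization of $R$ in $K(Y)$. The generic point of $Y_1$ has
homogeneous coordinates $g_0,\dots,g_r\in R'$. Choose a nonzero $g\in R$ vanishing on the image
of $Z$. Let $f$ be the product of $g$ and of all the nonzero elements among the $g_i$ and the
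$g_i-g_j$, and let $X'$ be a $p$-resolution of $(\Spec R',V(f))$.

At a point of $X'$, all the factors of $f$ are units times monomials in one regular system of
parameters. If $a$, $b$ and $a-b$ are of this form, then $a$ divides $b$ or $b$ divides $a$.
Indeed, otherwise we may cancel a common factor and assume that $a$ and $b$ are coprime
non-units. Then some parameter $z$ divides $a-b$, and it divides neither $a$ nor $b$. So two
coprime nontrivial monomials are associated in the regular local ring obtained by reducing
modulo $z$, which is absurd.

It follows that $(g_0,\dots,g_r)\OO_{X'}$ is invertible. Hence $X'$ maps to $Y_1$, and so to
$Y$. This morphism is projective, because $X'$ is projective over $R$, and its degree is a
power of $p$. The preimage of $Z$ is the support of a Cartier divisor contained in the snc
divisor $V(f)$, so it is a union of components of the latter.
\end{proof}

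Let $A$ be a standard ring, and let $R_1\supset A$ be a normal domain finite over $A$. If
$\pi\neq0$, we say that $R_1$ is \emph{tame} over $A$ when every prime of $R_1$ above $\pi A$
has ramification index prime to $p$ and separable residue field extension. If $\pi=0$, we say
so when $\Frac R_1$ is separable over $\Frac A$.

\begin{proposition}
\label{prop:tame}
Let $R$ be a normal complete domain of dimension at least two. Then there is a normal domain
$R_1\supset R$, finite of $p$-power degree over $R$, which is finite and tame over a standard
subring.
\end{proposition}

\begin{proof}
If $R$ is of type (L) and of characteristic $p$, take $R_1=R$ and use Theorem~\ref{thm:cg}. We
exclude this case from now on, and set $L=\Frac R$.

\subsection*{Step 1} We find a complete discrete valuation ring $O\subset R$, with perfect
residue field $k_0$, such that $K=\Frac O$ is algebraically closed in $L$, and such that
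Theorem~\ref{thm:epp} applies to $O\subset R_\fp$ for every minimal prime $\fp$ of the
uniformizer.

In type (F), replace the given $O$ by its integral closure in $R$. This is a finite extension,
because $R$ is finite over some $O\langle t_1,\dots,t_n\rangle$, whose fraction field is a
regular extension of $\Frac O$. The residue field of $R_\fp$ is finitely generated over $k_0$,
so its perfect subfields are algebraic over $k_0$.

In type (L), let $k$ be the residue field of $R$, and set $k_0=\bigcap_ik^{p^i}$. There is a
canonical embedding $W(k_0)\subset R$ of the ring of Witt vectors. Let $O$ be the integral
closure of $W(k_0)$ in $R$. Since $k_0$ is algebraically closed in $k$, every finite
subextension of $O$ is totally ramified. Its degree is thus bounded by the order of $p$ in
$R_\fp$. Hence $O$ is finite over $W(k_0)$, and $K$ is algebraically closed in $L$ by normality.

Let $N$ be the normalization of $R/\fp$. It is local, and its residue field $k_N$ is finite
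over $k$. A nonzero element of the largest perfect subfield $k'$ of $\Frac N$ has order zero at
every prime of $N$ of height one. So $k'\subset N$, and $k'$ embeds in $k_N$ over $k_0$. The
elements of $k'$ are separable over $k$, being $p^i$-th powers in $k_N$ for all $i$. For
$y\in k'$ we therefore have $k(y^{1/p^i})=k(y)$. The minimal polynomial of $y$ over $k$ is then
obtained from that of $y^{1/p^i}$ by raising the coefficients to the power $p^i$. These
coefficients lie in $k^{p^i}$ for all $i$, so $y$ is algebraic over $k_0$, as required.

\subsection*{Step 2} We make the multiplicities of the special fibre prime to $p$.

Choose $K'$ as in Theorem~\ref{thm:epp} for all the primes $\fp$ at once, and choose $K_1$ by
Lemma~\ref{lem:wild}. Let $O_1$ be the valuation ring of $K_1$, with uniformizer $\pi$ and
perfect residue field $k_1$. Let $R_1$ be the normalization of $R$ in $LK_1$. As $K$ is
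algebraically closed in $L$, the degree $[LK_1:L]$ is a power of $p$.

Let $\fp_1$ be a minimal prime of $\pi R_1$, and let $\fp'$ be a prime above it in the
normalization of $R$ in $LK'K_1$. The ramification index of $\fp_1$ over $O_1$ divides that of
$\fp'$ over $O_1$. By the choice of $K'$, the latter equals the ramification index of
$K'K_1/K_1$, which is prime to $p$.

\subsection*{Step 3} We choose the standard subring.

The ring $\bar R=(R_1/\pi R_1)_{\rm red}$ has pure dimension $n=\dim R-1$. In type (F), apply
Lemma~\ref{lem:noether} to $\bar R$, lift the $t_i$ to $R_1$, and set
$A=O_1\langle t_1,\dots,t_n\rangle$.

In type (L), take $\kappa[[t_1,\dots,t_n]]\subset\bar R$ as in Theorem~\ref{thm:cg}. Let $C$ be
a Cohen ring of $\kappa$. By formal smoothness, $C\to\kappa\subset\bar R$ lifts to $C\to R_1$.
Since $k_1$ is perfect, the composite $W(k_1)\to C\to R_1$ is the canonical map. The ring $O_1$
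is obtained from $W(k_1)$ by adjoining the root $\pi$ of an Eisenstein polynomial. Therefore
$\Lambda=C\otimes_{W(k_1)}O_1$ is a complete discrete valuation ring with uniformizer $\pi$ and
residue field $\kappa$, and it maps to $R_1$. Lift the $t_i$, and set
$A=\Lambda[[t_1,\dots,t_n]]$.

In both cases $A\to R_1$ is finite by completeness, and injective for reasons of dimension.
The primes above $\pi A$ are the minimal primes of $\pi R_1$. Their ramification indices are
prime to $p$ by Step 2, and their residue field extensions are separable by the choice of the
$t_i$.
\end{proof}

We now show that a tame extension is algebraic in one variable, although it may be ramified
along $\pi=0$. The notation is that of Section~\ref{sec:weier}.

\begin{proposition}
\label{prop:alg}
Let $R_1$ be finite and tame over a standard ring $A$, and let $g\in A$ be nonzero. Set
$F=\Frac A$ and $L_1=\Frac R_1$. After a change of the variables $t_i$, the following hold:
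\begin{itemize}
\item[(i)] $g$ is a unit times an element of $D$;
\item[(ii)] $L_1=FM$ for some subfield $M\subset L_1$ which is a finite extension of $\Frac D$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\pi\neq0$, let $e$ be a common multiple, prime to $p$, of the ramification indices above
$\pi A$. Let $\Lambda'$ be the valuation ring of the Galois extension of $\Frac\Lambda$
generated by $\pi^{1/e}$ and the $e$-th roots of unity. If $\pi=0$, set $\Lambda'=\Lambda$. Let
$H$ be the Galois group. Then $A'=A\otimes_\Lambda\Lambda'$ is a standard ring. We denote its
associated objects by $\pi'$, $\fa'$ and $D'=D\otimes_\Lambda\Lambda'$, and we set
$F'=\Frac A'$ and $L'=L_1\otimes_\Lambda\Lambda'$.

By Abhyankar's lemma, the normalization of $A'_{(\pi')}$ in $L'$ is finite \'etale over
$A'_{(\pi')}$. The residue field of $A'_{(\pi')}$ is infinite, so this algebra has a single
generator $w$, which we may take to be integral over $A'$. Its characteristic polynomial
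$P\in A'[W]$ has discriminant $\delta\notin\pi'A'$. The ring $C=A'[w]=A'[W]/(P)$ satisfies
$C\otimes_{A'}F'=L'$.

Write $g=\pi^ag_1$ with $g_1\notin\pi A$ (take $g_1=g$ if $\pi=0$). Make $g_1\delta$
distinguished by a substitution $t_i\mapsto t_i+t_n^{N_i}$. Such a substitution commutes with
$H$. This gives (i).

By \eqref{eq:weier} for $\delta^2$, there is $Q\in\fa'[W]$ with $\deg Q<\deg P$ such that
\[
P_1=P-\delta^2Q\in D'[W].
\]
Since $\delta$ is, up to sign, the norm of $P_W(w)$, where $P_W=\partial P/\partial W$, we have
an identity $\delta=c\,P_W(w)$ with $c\in C$. Write $P(w+z)=P_W(w)z+z^2G(z)$ with $G\in C[z]$.
Then
\[
P_1(w+\delta cy)=\delta^2\bigl(y+c^2y^2G(\delta cy)-Q(w+\delta cy)\bigr).
\]
Modulo $\fa'$, the polynomial in brackets has the simple root $y=0$. By Hensel's lemma it has a
root $y\in\fa'C$. Thus $w_1=w+\delta cy$ is a root of $P_1$, and $w_1\equiv w$ modulo $\fa'C$.
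Hence $w_1$ is integral over $D$, and $C=A'[w_1]$ by Nakayama's lemma.

Let $(b_i)$ be a basis of $\Frac\Lambda'$ over $\Frac\Lambda$, and let $(b_i^*)$ be the dual
basis for the trace form. The group $H$ acts on $L'$ with invariants $L_1$. The elements
\[
m_{ij}=\sum_{h\in H}h(b_iw_1^j)\in L_1,\qquad 0\leq j<\deg P,
\]
are algebraic over $\Frac D$. Let $M$ be the field which they generate over $\Frac D$. We have
$w_1^j=\sum_ib_i^*m_{ij}$, and the $w_1^j$ span $L'$ over $F'$. Consequently
$FM\otimes_\Lambda\Lambda'=L'$, which proves (ii).
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:complete}}
We use induction on the dimension $d$. By Lemma~\ref{lem:one}, it suffices to find a
$p$-resolution of $(\Spec R,V(f))$, where $R$ is a normal complete domain of dimension $d$ and
$f\in R$ is nonzero. If $d\leq1$, the identity is one. Suppose that $d\geq2$.

\subsection*{Step 1} We pass to a relative curve.

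Take $R_1\supset A$ as in Proposition~\ref{prop:tame}. Choose a nonzero $g\in A$ which is
divisible by $f$ in $R_1$, and apply Proposition~\ref{prop:alg}. We may then assume that
$g\in D$, and we have $L_1=FM$. All composita below are taken in an algebraic closure of $L_1$.

Let $K_1$ be the algebraic closure of $K_B=\Frac B$ in $L_1$. The field
$F\subset K_B((t_n))$ is a regular extension of $K_B$, so $[K_1:K_B]\leq[L_1:F]$. Enlarging
$M$, we may assume that $K_1\subset M$. Then $M$ is a function field in one variable over
$K_1$, and $K_1$ is algebraically closed in $M$.

For a finite purely inseparable extension $K_2/K_1$, let $Y$ be the normalization of $\Spec D$
in $MK_2$, and let $S$ be the normalization of $\Spec B$ in $K_2$. Then $Y$ is of finite type
over $S$, and its generic fibre is a geometrically irreducible curve. Over a perfect field,
normal curves are smooth and reduced finite schemes are \'etale. We may therefore choose $K_2$
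so that the generic fibre of $Y$ is smooth and the reduced generic fibre of $V(g)$ is \'etale.

\subsection*{Step 2} We resolve the curve.

The scheme $S$ is the spectrum of a complete domain of dimension $d-1$, so it is universally
$p$-resolvable. By Theorem~\ref{thm:temkin}(ii), the pair $(Y,V(g))$ has a $p$-resolution $Y'$
with $K(Y')=MK'$, where $[K':K_1]$ is a power of $p$.

Set $L_2=L_1K'$. Since $K_1$ is algebraically closed in $L_1$, the separable part of $K'/K_1$
is linearly disjoint from $L_1$. Hence $[L_2:L_1]$ is a power of $p$.

\subsection*{Step 3} We return to $R$.

Set $Y'_A=Y'\times_{\Spec D}\Spec A$. This scheme is projective over $A$. Since $D\to A$ is
regular, $Y'_A$ is regular, and the zero set of $g$ in it is an snc divisor. Its generic fibre
over $A$ is the spectrum of the finite $F$-algebra $K(Y')\otimes_{\Frac D}F$, which maps onto
$FMK'=L_2$. So $Y'_A$ has a connected component $X'$ with function field $L_2$.

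As $X'$ is normal and $R_1\subset L_2$ is integral over $A$, the morphism $X'\to\Spec A$
factors through $\Spec R_1$. The resulting morphism $X'\to\Spec R$ is a projective alteration,
and its degree $[L_2:L_1][L_1:\Frac R]$ is a power of $p$. Finally, $f$ divides $g$, so the
zero set of $f$ in $X'$ is a union of components of that of $g$. \qed

\subsubsection*{Proof of Theorem~\ref{thm:formal}}
Replacing $R$ by a quotient, we may assume that $R$ is a domain and that $X$ dominates
$\Spec R$. If $R$ is flat over $O$, apply Theorem~\ref{thm:complete} and
Theorem~\ref{thm:temkin}(i). Otherwise $X$ is of finite type over a field, and
Theorem~\ref{thm:temkin}(i) applies directly. \qed

\section{Approximation of alterations}
\label{sec:approx}

It remains to pass from a completion to a henselian ring. As in \cite{AB}, we approximate the
equations of our objects together with the cofactors in a system of identities between them.

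\begin{proposition}
\label{prop:descent}
Let $(R,\fm)$ be a quasi-excellent henselian normal local domain, and let $f\in R$ be nonzero.
If $(\Spec\hR,V(f))$ has a $p$-resolution, then $(\Spec R,V(f))$ has one of the same degree.
\end{proposition}

\begin{proof}
Note that $\hR$ is a normal domain, because $R\to\hR$ is regular. Let
$\hX\subset\PP^N_{\hR}$ be a $p$-resolution, and let $\hat E_1,\dots,\hat E_s$ be the
irreducible components of the zero set of $f$ in $\hX$. For $J\subset\{1,\dots,s\}$, let
$\hat E_J$ be the scheme-theoretic intersection of the $\hat E_j$ with $j\in J$, where
$\hat E_\varnothing=\hX$. Each $\hat E_J$ is empty or regular of pure codimension $|J|$ in $\hX$.

\subsection*{Step 1} We write down the identities.

Set $S=\hR[T_0,\dots,T_N]$. Let $u$ and $v_j$ be rows of homogeneous generators of the prime
ideals of $\hX$ and $\hat E_j$ in $S$. Let $u_J$ be the concatenation of $u$ and of the $v_j$
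with $j\in J$. Choose a homogeneous matrix $\alpha_J$ whose columns generate the relations
among the entries of $u_J$. Thus
\begin{equation}
\label{eq:syz}
u_J\,\alpha_J=0\quad\text{for all }J.
\end{equation}
The zero set of $f$ in $\hX$ is $\bigcup_j\hat E_j$. Hence there is an integer $m$ for which
we have identities
\begin{equation}
\label{eq:null}
f=v_j\,\beta_j,\qquad (T_i\,g_1\cdots g_s)^m=u\,\gamma_{i,g}+f\,\varepsilon_{i,g}.
\end{equation}
Here $1\leq j\leq s$, $0\leq i\leq N$, and $g=(g_1,\dots,g_s)$ runs over all choices of an
entry $g_j$ of each $v_j$. The columns $\beta_j$, $\gamma_{i,g}$ and the polynomials
$\varepsilon_{i,g}$ have homogeneous entries in $S$.

Fix the degrees of all these polynomials, and regard their coefficients as unknowns. Then
\eqref{eq:syz} and \eqref{eq:null} form a finite polynomial system over $R$ with a solution in
$\hR$. Choose $\nu\geq2$ greater than the integers $r$ given by Lemma~\ref{lem:gr} for the
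ideal $\fm S$ and all the pairs $(u_J,\alpha_J)$. By Theorem~\ref{thm:popescu}, the system has a
solution in $R$ which is congruent to the given one modulo $\fm^\nu$. We mark its members by
primes.

Let $E_J\subset\PP^N_R$ be defined by $u'_J$, and set $X=E_\varnothing$ and $E_j=E_{\{j\}}$. By
\eqref{eq:null}, the zero set of $f$ in $X$ is $\bigcup_jE_j$. The schemes $E_J$ and $\hat E_J$
coincide modulo $\fm^2$. By \eqref{eq:syz} and Lemma~\ref{lem:gr},
\begin{equation}
\label{eq:gr}
\gr_\fm\bigl(R[T]/(u'_J)\bigr)=\gr_\fm\bigl(S/(u_J)\bigr),
\end{equation}
compatibly with the grading by the degree in $T$.

\subsection*{Step 2} The scheme $X$ is regular and integral, and $\bigcup_jE_j$ is an snc divisor.

Let $x$ be a point of the common closed fibre of $E_J$ and $\hat E_J$. By \eqref{eq:gr}, the
two local rings at $x$ have isomorphic $\fm$-adic graded rings. So they have the same
dimension, by \cite[Thm.\,15.7]{Ma}. They agree modulo $\fm^2$, so they also have the same
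embedding dimension. Hence $\OO_{E_J,x}$ is regular, of the same dimension as
$\OO_{\hat E_J,x}$.

This holds for all $J$. Therefore $\OO_{X,x}$ is regular, and the $E_j$ passing through $x$ are
defined by distinct members of a regular system of parameters. These properties pass to
generizations, and every point of the proper $R$-scheme $X$ specializes to the closed fibre.
So they hold everywhere on $X$.

The closed fibre of $\hX$ is connected, since $\hX$ is connected and proper over a complete
local ring. Every connected component of $X$ meets this fibre. Thus $X$ is connected, and hence
integral.

\subsection*{Step 3} The morphism $X\to\Spec R$ is an alteration of the same degree as
$\hX\to\Spec\hR$.

Let $M_q$ and $\hat M_q$ be the parts of degree $q$ of $R[T]/(u')$ and $S/(u)$. They are finite
modules over $R$ and $\hR$, respectively, and by \eqref{eq:gr} they have the same
Hilbert--Samuel function. The multiplicity of a finite module over a local domain is its rank
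times the multiplicity of the domain \cite[Thm.\,14.8]{Ma}. Since $R$ and $\hR$ have the same
dimension and multiplicity, $M_q$ and $\hat M_q$ have the same rank for every $q$.

So the generic fibres of $X$ and $\hX$ have the same Hilbert polynomial, namely the constant
$[K(\hX):\Frac\hR]$. The generic fibre of $X$ is therefore finite of that degree.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:main}}
Replacing $R$ by a quotient, we may assume that $R$ is a domain and that $X$ dominates
$\Spec R$. Let $R'\supset R$ be a normal domain finite over $R$. Then $R'$ is local, henselian
and quasi-excellent, and its completion is a complete domain of type (L). By
Theorem~\ref{thm:complete} and Proposition~\ref{prop:descent}, the pair $(\Spec R',V(f))$ has a
$p$-resolution for every nonzero $f\in R'$. By Lemma~\ref{lem:one}, the ring $R$ is universally
$p$-resolvable. The assertion now follows from Theorem~\ref{thm:temkin}(i). \qed
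\medskip

We finish with the application to arbitrary quasi-excellent schemes.

\subsubsection*{Proof of Corollary~\ref{cor:nis}}
Let $R$ be the henselization of $\OO_{X,x}$. It is quasi-excellent and flat over $X$, so the
preimage of $Z$ is nowhere dense in $\Spec R$. Apply Theorem~\ref{thm:main} to each irreducible
component of $\Spec R$.

The ring $R$ is the filtered colimit of the rings of affine \'etale neighbourhoods $(U,u)$ of
$x$ with $\kappa(u)=\kappa(x)$. For a suitable $U$, the components of $\Spec R$, their
$p$-resolutions and the components of the divisors all descend to $U$. We obtain projective
morphisms $U_i'\to U_i$, where the $U_i$ are the irreducible components of $U$ through $u$.

The homomorphism $\OO_{U,u}\to R$ is faithfully flat and ind-\'etale. Hence, at the points
above $u$, the scheme $U'_i$ is regular and the preimage of $Z$ is an snc divisor. By
quasi-excellence, this remains true on an open neighbourhood of the fibre over $u$. By
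properness, it holds everywhere after shrinking $U$. The base change of $U_i'$ to $R$ is
integral, so only one component of $U_i'$ meets that fibre. After shrinking $U$ once more, the
$U_i$ are all the components of $U$, and each $U'_i$ is integral. The degree of $U'_i\to U_i$ is
that of its base change to $R$, which is a power of $p$. \qed

\end{document}
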